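\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\k}{\mathsf k}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bul}{\bullet}
\newcommand{\xra}{\xrightarrow}
\newcommand{\op}{\mathrm{op}}
\newcommand{\modd}{\mathrm{mod{-}}}
\newcommand{\grmod}{\mathrm{grmod{-}}}
\newcommand{\Dfl}{D^b_{fl}}
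\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gldim}{gl.dim}

\title[Thick subcategories on zero-dimensional schemes]
{Classification of thick subcategories on Golod and some Gorenstein zero-dimensional schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all thick triangulated subcategories in $D^b(\coh X)$ for a large class of connected zero-dimensional schemes $X$ that are not complete intersections. Proper thick subcategories correspond bijectively to semibricks, that is, to sets of pairwise orthogonal bricks, over an explicit graded algebra. Together with the known case of complete intersections, this covers all infinitesimal neighborhoods of a smooth point, all zero-dimensional subschemes of smooth surfaces, all Gorenstein zero-dimensional subschemes of smooth threefolds, and compressed Gorenstein schemes of socle degree other than three. We also obtain a criterion of generation on affine schemes of any dimension with such singularities. One ingredient holds for every local ring: the lattice of thick subcategories supported at the closed point depends only on the Koszul complex.
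\end{abstract}

\maketitle

\section{Introduction}

This paper is about thick triangulated subcategories in $D^b(\coh X)$, where $X=\Spec R$ is an affine Noetherian scheme, and above all about the case of an Artinian local ring $R$. The subcategories that consist of perfect complexes were classified by Hopkins and Neeman. We will use the following special case of their theorem.

\begin{theorem}[See \cite{Ne}]
\label{theorem_HN}
Over a commutative Noetherian local ring, perfect complexes with cohomology of finite length form a minimal nonzero thick subcategory.
\end{theorem}

For the whole bounded derived category the answer is known for complete intersections, by work of Stevenson \cite{St} and of Carlson and Iyengar. See \cite{LP} for an extension to derived complete intersections.

\begin{theorem}[See {\cite[Th. 5.6, Remark 5.12]{CI}}]
\label{theorem_CI}
Let $R$ be an Artinian local complete intersection of codimension $c$ with residue field $\k$. Thick subcategories in $D^b(\modd R)$ correspond bijectively to specialization-closed sets of homogeneous prime ideals in $\k[\chi_1,\ldots,\chi_c]$.
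\end{theorem}

For other rings the available classifications concern subcategories that contain $R$. An Artinian local ring is \emph{dominant} in the sense of Takahashi \cite{Ta} if no thick subcategory lies strictly between $\Perf R$ and $D^b(\modd R)$. Kobayashi and Mifune \cite{KM} recently proved that Golod rings are dominant. Kimura \cite{Ki} proved the same for finite-dimensional Gorenstein algebras with $\m^3=0$ and embedding dimension at least three.

Such subcategories are only a small part of the picture. By a theorem of Pollitz \cite{Po}, every local ring that is not a complete intersection has nonzero thick subcategories with no nonzero perfect complexes at all. Elagin and Lunts \cite{EL} examined them for the simplest schemes
$$X_N=\Spec \k[y_1,\ldots,y_N]/(y_1,\ldots,y_N)^2,\qquad N\ge 2.$$
They described the subcategories generated by complexes with two-dimensional cohomology, found an infinite descending binary tree among these, and suggested that the full lattice is wild.

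\medskip
Here we describe the full lattice, for $X_N$ and for many other schemes. Let $(R,\m,\k)$ be a Noetherian local ring and let $K$ be the Koszul complex on a minimal set of generators of $\m$. Put
$$A(R):=\Ext^\bul_K(\k,\k)^{\op}.$$
For any $M\in D^b(\modd R)$ the space $\Ext^\bul_R(M,\k)=\Ext^\bul_K(K\otimes_RM,\k)$ is a graded right $A(R)$-module. For a complete intersection, $A(R)$ is the polynomial algebra of Theorem~\ref{theorem_CI}. Suppose $R$ is \emph{not} a complete intersection. We say that
\begin{itemize}
\item $R$ is of \emph{type} (F) if it is Golod, that is, if $A(R)$ is a free algebra;
\item $R$ is of \emph{type} (G) if it is Gorenstein and $\gldim A(R)\le 2$.
\end{itemize}

A \emph{brick} is a nonzero finitely presented graded module whose nonzero homogeneous endomorphisms, of any degree, are all invertible. Bricks are taken up to isomorphism and shift. A \emph{semibrick} is a set $\cS$ of bricks with no nonzero homomorphisms of any degree between different members. A module is \emph{$\cS$-filtered} if it has a finite filtration whose quotients are shifts of members of $\cS$.

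We write $\Dfl(R)$ for the category of complexes with cohomology of finite length. For Artinian $R$ it is all of $D^b(\modd R)$. Our main result is the following.

\begin{theoremintro}[See Theorem~\ref{theorem_main}]
\label{intro_main}
Let $R$ be a local ring of type {\rm (F)} or {\rm (G)}. Then there is a bijection
\begin{align*}
\{\text{semibricks over $A(R)$}\}&\longleftrightarrow
\{\text{proper thick subcategories in $\Dfl(R)$}\},\\
\cS&\longmapsto T_\cS:=\{M\mid \Ext_R^\bul(M,\k)\ \text{is $\cS$-filtered}\}.
\end{align*}
One has $T_\cS\subset T_{\cS'}$ if and only if all members of $\cS$ are $\cS'$-filtered.
\end{theoremintro}

Single bricks give the minimal nonzero subcategories, and finite semibricks give the finitely generated ones. Perfect complexes correspond to the one brick $\k$.

Theorems~\ref{theorem_CI} and~\ref{intro_main} together classify thick subcategories in $D^b(\coh X)$ for the following connected zero-dimensional schemes $X$ (see Example~\ref{example_rings}):
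\begin{enumerate}
\item any infinitesimal neighborhood of a point on a smooth variety;
\item any subscheme of a smooth surface;
\item any Gorenstein subscheme of a smooth threefold;
\item any compressed Gorenstein scheme of socle degree $\ne 3$, in particular a generic Gorenstein scheme with given embedding dimension and socle degree $\ne 3$.
\end{enumerate}
We know of no earlier statement that classifies all thick subcategories over an Artinian local ring other than a complete intersection. The bricks themselves cannot be listed: they always include all finite-dimensional bricks over a free algebra in two variables (Proposition~\ref{prop_wild}).

The first step of the proof needs no assumptions on the ring.

\begin{theoremintro}[See Theorem~\ref{theorem_koszul}]
\label{intro_koszul}
For any Noetherian local ring $R$, the lattices of thick subcategories in $\Dfl(R)$ and in $D^b(K)$ are isomorphic.
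\end{theoremintro}

For instance, the lattice attached to a fat point in the plane depends only on the residue field and on the number of equations.

In arbitrary dimension we get a criterion of generation that treats complete intersections and the new cases in the same way.

\begin{theoremintro}[See Theorem~\ref{theorem_global}]
\label{intro_global}
Let $R$ be a commutative Noetherian ring such that every $R_\p$ is a complete intersection or is of type {\rm (F)} or {\rm (G)}. Let $M,M'\in D^b(\modd R)$. Then $M\in\langle M'\rangle$ if and only if, for every prime $\p$, the $A(R_\p)$-module $\Ext^\bul_{R_\p}(M_\p,\k(\p))$ can be obtained from $\Ext^\bul_{R_\p}(M'_\p,\k(\p))$ by shifts, kernels, cokernels and extensions.
\end{theoremintro}

This applies whenever the local rings have embedding codepth at most two, or are Gorenstein of codepth at most three. Some restriction is necessary: the criterion fails for a subscheme of length $5$ in affine $3$-space (Example~\ref{example_failure}). In the last section we determine which homogeneous matrices become invertible in an arbitrary graded universal localization of a free algebra. For localizations at elements, the invertible elements were found in \cite{EL}.

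\medskip
Several of our tools are known. The passage through the Koszul complex was used for complete intersections in \cite{ABIM} and \cite{CI}, and it also plays a central role in \cite{Po}. Thick subcategories were compared with wide subcategories by Hovey \cite{Ho} and, in the hereditary case, by Br\"uning \cite{Br}. The relation between wide subcategories and semibricks is due to Ringel \cite{Ri}. Lemma~\ref{lemma_chain} is a variant of Cohn's chain conditions for bound modules \cite[Ch. 5]{Co}. Orthogonal sets of bound modules appear in Schofield's description of universal localizations of hereditary rings \cite{Sc}, and orthogonal bricks are used for curves in \cite{EL2}.

Thus, once Theorem~\ref{intro_koszul} is available, the argument in type (F) follows a known pattern. Type (G) needs new arguments, because $A(R)$ is then neither hereditary nor Noetherian. They are contained in Propositions~\ref{prop_vanishing} and~\ref{prop_socle}. The first of these is related to Kimura's theorem, whose proof also exploits exponential growth.

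\subsection{Conventions and notation}

Local rings are commutative and Noetherian. Gradings are cohomological. A thick subcategory is a full triangulated subcategory closed under direct summands, and $\langle\cG\rangle$ is the thick subcategory generated by $\cG$.

Let $A=\k\oplus A_1\oplus A_2\oplus\ldots$ be a connected graded algebra. Modules over $A$ are graded, and are right modules unless stated otherwise. We put $M[j]_i=M_{i+j}$, $M_{\ge n}=\oplus_{i\ge n}M_i$ and $M_{<n}=M/M_{\ge n}$. The symbols $\Hom_A$ and $\Ext^i_A$ denote direct sums over all internal degrees. The socle $\soc M$ consists of the elements killed by $A_{\ge1}$.

If $A$ is graded coherent, then finitely presented modules and homomorphisms of degree zero form an abelian category $\grmod A$. A full subcategory of it containing $0$ is \emph{wide} if it is closed under shifts, kernels, cokernels and extensions. The category of $\cS$-filtered modules is denoted by $\Filt\cS$.

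\section{Passing to the Koszul complex}

Let $(R,\m,\k)$ be any local ring and let $y_1,\ldots,y_n$ be minimal generators of $\m$. The Koszul complex $K=\Lambda_R(\xi_1,\ldots,\xi_n)$, with $d\xi_j=y_j$, is a commutative dg algebra in non-positive degrees, and $H^0(K)=\k$. Let $D^b(K)$ be the derived category of dg $K$-modules with finite-dimensional total cohomology. By truncation, each of its objects is an iterated extension of shifts of $\k$. We have the functors of extension and restriction of scalars
$$i^*=K\otimes_R-\colon D^b(\modd R)\to D^b(K),\qquad i_*\colon D^b(K)\to\Dfl(R).$$

\begin{lemma}
\label{lemma_down}
For $M\in\Dfl(R)$ one has $\langle i_*i^*M\rangle=\langle M\rangle$.
\end{lemma}
\begin{proof}
Any $y\in\m$ acts nilpotently on $M$, because $\End(M)$ has finite length. So for large $r$ we have $\Cone(y^r)\cong M\oplus M[1]$, and this object lies in $\langle\Cone(y)\rangle$ by the octahedral axiom. Hence $\langle\Cone(y)\rangle=\langle M\rangle$. Apply this successively to $y_1,\ldots,y_n$.
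\end{proof}

\begin{lemma}
\label{lemma_split}
The counit $i^*i_*\k\to\k$ is a split epimorphism in $D^b(K)$.
\end{lemma}
\begin{proof}
Let $U\to\k$ be the acyclic closure. It is a resolution of $\k$ obtained from $K$ by adjoining exterior and divided power variables of degrees $\le-2$. By the theorem of Gulliksen and Schoeller \cite[\S6.3]{Av}, $d(U)\subset\m U$. So $U\otimes_R\k$ has zero differential. Sending the new variables and their divided powers to zero, we get a morphism of dg $K$-modules
$$U\to U\otimes_R\k\to K\otimes_R\k=i^*i_*\k.$$
Its composition with the counit is the quasi-isomorphism $U\to\k$.
\end{proof}

\begin{lemma}
\label{lemma_up}
For $X\in D^b(K)$ one has $\langle i^*i_*X\rangle=\langle X\rangle$.
\end{lemma}
\begin{proof}
We have $i^*i_*X=(K\otimes_RK)\otimes_KX$. The algebra $K\otimes_RK$ is the exterior algebra over $K$ on the cycles $\xi_j\otimes1-1\otimes\xi_j$. These cycles generate the kernel $J$ of the multiplication $K\otimes_RK\to K$. The powers of $J$ form a finite filtration whose quotients are finite sums of shifts of the diagonal bimodule $K$. Put $\Psi:=J[1]\otimes^L_K-$. It follows that both $i^*i_*X$ and $\Psi X$ lie in $\langle X\rangle$. Also, there is a triangle
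$$i^*i_*X\to X\xra{\eta_X}\Psi X\to i^*i_*X[1],$$
natural in $X$. By Lemma~\ref{lemma_split}, $\eta$ vanishes on shifts of $\k$.

Define natural transformations $\eta^r\colon \mathrm{id}\to\Psi^r$ by $\eta^r_X:=\eta_{\Psi^{r-1}X}\circ\ldots\circ\eta_X$. Let $X'\to X\xra{v}X''\to X'[1]$ be a triangle with $\eta^r_{X'}=0$ and $\eta^s_{X''}=0$. By naturality $\eta^r_X=av$ for some $a\colon X''\to\Psi^rX$, and then
$$\eta^{r+s}_X=\eta^s_{\Psi^rX}\circ a\circ v=\Psi^s(a)\circ\eta^s_{X''}\circ v=0.$$
Therefore for every $X\in D^b(K)$ there is $r$ with $\eta^r_X=0$. Then $X[1]$ is a direct summand of $\Cone(\eta^r_X)$. This cone is an iterated extension of the objects $i^*i_*\Psi^jX[1]$, $0\le j<r$. They lie in $\langle i^*i_*X\rangle$, since $\Psi^jX\in\langle X\rangle$.
\end{proof}

Lemmas~\ref{lemma_down} and~\ref{lemma_up} immediately give

\begin{theorem}
\label{theorem_koszul}
For any local ring $R$ the assignments
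$$T\mapsto\{X\in D^b(K)\mid i_*X\in T\},\qquad T'\mapsto\{M\in\Dfl(R)\mid i^*M\in T'\}$$
are mutually inverse isomorphisms between the lattices of thick subcategories in $\Dfl(R)$ and in $D^b(K)$.
\end{theorem}

\begin{corollary}
\label{cor_P}
The subcategory $\cP:=\{X\in D^b(K)\mid\dim\Ext^\bul_K(X,\k)<\infty\}$ is a minimal nonzero thick subcategory, and $\cP=\langle K\rangle$.
\end{corollary}
\begin{proof}
Under Theorem~\ref{theorem_koszul} it corresponds to the complexes $M\in\Dfl(R)$ with $\dim\Ext^\bul_R(M,\k)<\infty$, that is, to the perfect ones. So $\cP$ is minimal by Theorem~\ref{theorem_HN}. Clearly $K\in\cP$.
\end{proof}

Suppose now that $R$ is Gorenstein of codimension $c=n-\dim R$. There is an isomorphism of dg $K$-modules $K\cong\Hom_R(K,R)[n]$, so $R\Hom_K(-,K)\cong R\Hom_R(-,R)[n]$. Hence $R\Hom_K(-,K)$ is a duality on $D^b(K)$. It preserves $\cP$, and
\begin{equation}
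\label{eq_gor}
R\Hom_K(\k,K)\cong\k[c].
\end{equation}

\begin{lemma}
\label{lemma_factor}
Let $R$ be Gorenstein, let $T\subset D^b(K)$ be a nonzero thick subcategory, and let $P\in\cP$. Then all morphisms $P\to\k[j]$ and $\k[j]\to P$ in $D^b(K)$ become zero in $D^b(K)/T$.
\end{lemma}
\begin{proof}
Choose $X\in T$ whose top nonzero cohomology is in degree $0$. Take a morphism $X\to H^0(X)\to\k$ that is nonzero on $H^0$, and a class in $H^0(X)$ that goes to $1$. This factors the augmentation as $K\to X\to\k$. Tensoring with $P$, we see that $P\to P\otimes^L_K\k$ factors through $P\otimes^L_KX$. The latter object is in $T$, because $P\in\langle K\rangle$. By adjunction, any morphism $P\to\k[j]$ factors through $P\to P\otimes^L_K\k$. This proves the first statement. The second follows by applying the first to the images of $T$ and $P$ under the duality.
\end{proof}

\section{Two classes of local rings}
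\label{section_rings}

Put $\cA(R):=R\End_K(\k)^{\op}$. This is a dg algebra with cohomology $A(R)$. Since $\k$ generates $D^b(K)$, there is an equivalence
\begin{equation}
\label{eq_equiv}
R\Hom_K(-,\k)\colon D^b(K)^{\op}\xra{\sim}\Perf\cA(R).
\end{equation}
It sends $\k$ to $\cA(R)$, and $\cP$ to the subcategory of objects with finite-dimensional cohomology. The image of $i^*M$ has cohomology $\Ext^\bul_R(M,\k)$.

Write $\widehat R=Q/I$, where $(Q,\mathfrak n)$ is regular and $I\subset\mathfrak n^2$. We use the following standard facts about the homotopy Lie algebra $\pi^\bul(R)$, see \cite[\S\S7, 8, 10]{Av} and \cite{Av2}.
\begin{enumerate}
\item[(a)] $A(R)^{\op}$ is the enveloping algebra of $\pi^{\ge2}(R)$. One has $A(R)_1=0$, and $\dim A(R)_2$ is the minimal number of generators of $I$.
\item[(b)] If $A(R)$ has polynomial growth, then $R$ is a complete intersection (Gulliksen).
\item[(c)] $R$ is Golod if and only if $A(R)$ is free. It then has $\dim H^{-j}(K)$ generators of degree $j+1$ for each $j\ge1$.
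\item[(d)] If $0\ne f\in I$ and $Q/(f)\to\widehat R$ is a Golod homomorphism, then $\pi^{\ge2}(R)\to\pi^{\ge2}(Q/(f))$ is onto and its kernel is a free Lie algebra. The target is one-dimensional and lies in degree $2$.
\end{enumerate}
In the situation of (d), $A(R)$ is an Ore extension of a free algebra by one variable. Hence $\gldim A(R)\le2$.

\begin{example}
\label{example_rings}
Assume that $R$ is not a complete intersection.
\begin{enumerate}
\item $R$ is of type (F) if $\widehat R=Q/\mathfrak n^s$, or if the embedding codepth $n-\operatorname{depth}R$ is at most $2$. See \cite[\S\S5.2, 5.3]{Av}.
\item $R$ is of type (G) if it is Gorenstein of codimension $3$, or if it is Artinian Gorenstein and $R/\soc R$ is Golod. In both cases there is a Golod homomorphism as in (d). See \cite{AKM} and \cite[Th. 4.6]{Gu} for the first case, and the main theorem of \cite{Gu} for the second.
\item By \cite[Prop. 6.3]{RS}, $R/\soc R$ is Golod if $R$ is a compressed Artinian Gorenstein ring of socle degree $s$, $2\le s\ne3$. (Compressed means of the largest length for the given embedding dimension and socle degree.) So these rings are of type (G). They include all Gorenstein rings with $\m^3=0$ that are not complete intersections.
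\end{enumerate}
\end{example}

A connected graded algebra $A$ is \emph{regular of dimension two} if $\gldim A=2$, $\Ext^i_A(\k,A)=0$ for $i\ne2$, and $\dim\Ext^2_A(\k,A)=1$. No Noetherian or growth condition is imposed.

\begin{theorem}[See {\cite[Th. 0.1]{Zh}} and \cite{Pi}]
\label{theorem_ZP}
A regular algebra of dimension two has the form
$$A=\k\{x_1,\ldots,x_e\}/(x_1x_1'+\ldots+x_ex_e'),\qquad 2\le e<\infty.$$
Here $(x_i)$ and $(x_i')$ are two homogeneous free generating sets of the free algebra, and $\ell=\deg x_i+\deg x_i'$ does not depend on $i$. Such an algebra is graded coherent on both sides.
\end{theorem}

Put $d_i=\deg x_i$. The minimal resolution of $\k$ is
\begin{equation}
\label{eq_res}
0\to A[-\ell]\xra{(x_i')}\oplus_iA[-d_i]\xra{(x_i)}A\to\k\to0,
\end{equation}
and its dual is a resolution of the left module $\k[\ell]$.

\begin{definition}
A connected graded algebra is of \emph{type} (F) if it is free on $e$ homogeneous generators, $2\le e<\infty$. It is of \emph{type} (G) if it is regular of dimension two and $e\ge3$.
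\end{definition}

Algebras of both types are graded coherent and have global dimension at most two.

\begin{prop}
\label{prop_types}
If a local ring $R$ is of type {\rm (F)} or {\rm (G)}, then $A=A(R)$ is an algebra of the same type. In type {\rm (F)} one has $\dim A_2\ge2$. In type {\rm (G)} one has $\dim A_2\ge4$ and $\ell\ge5$.
\end{prop}
\begin{proof}
Type (F) follows from (a) and (c). Let $R$ be of type (G). By (b), $d:=\gldim A$ is $1$ or $2$. The last map in the minimal resolution of the left module $\k$ is injective and has entries in $A_{\ge1}$. Hence $\Hom_A(\k,A)=\soc A=0$.

The image of $K$ under \eqref{eq_equiv} has cohomology $\k$. So there is an Eilenberg--Moore spectral sequence
$$\Ext^i_A(\k,A)\Longrightarrow\Ext^\bul_K(\k,K).$$
Only the columns $i=1,2$ can be nonzero, so it degenerates. By \eqref{eq_gor}, the space $\Ext^1_A(\k,A)\oplus\Ext^2_A(\k,A)$ is one-dimensional.

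The map $\Ext^d_A(\k,A)\to\Ext^d_A(\k,\k)$ is onto. If $d=1$, it follows that $A$ has one generator, contrary to (b). So $d=2$ and $A$ is regular. If $e=2$, then the Hilbert series of $A$ is $(1-t^{d_1})^{-1}(1-t^{d_2})^{-1}$, again contrary to (b). Thus $e\ge3$.

Comparing degrees in the spectral sequence gives $2-\ell=-c$. A Gorenstein ring of codimension at most two is a complete intersection, so $c\ge3$ and $\ell\ge5$. Finally, $I$ needs more than $c$ generators, so $\dim A_2\ge4$ by (a).
\end{proof}

\section{Modules over algebras of types (F) and (G)}

In this section $A$ is an algebra of type (F) or (G).

\subsection{Wide subcategories and semibricks}

The following is a graded form of Ringel's simplification.

\begin{lemma}[See {\cite[1.2]{Ri}}]
\label{lemma_ringel}
For any semibrick $\cS$ the subcategory $\Filt\cS\subset\grmod A$ is wide. Its simple objects are the shifts of the members of $\cS$.
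\end{lemma}

\begin{lemma}
\label{lemma_proper}
Let $\cS$ be a semibrick. If $\k\in\Filt\cS$, then $\cS=\{\k\}$. In any case $A\notin\Filt\cS$.
\end{lemma}
\begin{proof}
If $\k\in\Filt\cS$ then $\k\in\cS$. Every brick maps onto a shift of $\k$, so $\cS=\{\k\}$. If $A\in\Filt\cS$, then $\k\in\Filt\cS$ as a cokernel of a map of free modules. Then $A\in\Filt\{\k\}$, which is absurd since $\dim A=\infty$.
\end{proof}

\begin{lemma}
\label{lemma_chain}
Let $M\in\grmod A$, and suppose $\Tor_1^A(M,\k)$ lies in degrees $\le b$. Let $M'\subset M$ be a finitely generated submodule with $\pd M/M'\le1$. Then $M'$ is the direct sum of a free module and a module generated in degrees $<b$.

Consequently, a strict chain of such submodules having no nonzero free summands has length at most $\dim M_{<b}$.
\end{lemma}
\begin{proof}
Since $\Tor_2^A(M/M',\k)=0$, the space $\Tor_1^A(M',\k)$ embeds in $\Tor_1^A(M,\k)$. So all relations in a minimal presentation of $M'$ have degree $\le b$. They involve only generators of degree $<b$, and the other generators span a free summand. If there is no free summand, then $M'$ is determined by its components of degree $<b$.
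\end{proof}

\begin{prop}
\label{prop_length}
Let $\cW\subset\grmod A$ be a wide subcategory such that $A\notin\cW$ and $\pd M\le1$ for all $M\in\cW$. Then $\cW=\Filt\cS$ for a semibrick $\cS$.
\end{prop}
\begin{proof}
A wide subcategory is closed under summands, so objects of $\cW$ have no nonzero free summands. By Lemma~\ref{lemma_chain}, every object of the abelian category $\cW$ has finite length. Let $\cS$ be the set of its simple objects, up to isomorphism and shift.
\end{proof}

\subsection{A vanishing statement in type (G)}
\label{section_G}

Now let $A$ be of type (G). The remarks preceding Proposition~\ref{prop_vanishing} apply to left modules as well as to right ones.

By \eqref{eq_res} and its dual, for any module $V$ we have, up to a shift,
\begin{equation}
\label{eq_soc}
\Tor_2^A(V,\k)\cong\soc V.
\end{equation}
So a finitely presented module $M$ has finite-dimensional socle, and
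\begin{equation}
\label{eq_pd}
\pd M\le1\iff\soc M=0.
\end{equation}
Let $\tau M$ be the sum of all finite-dimensional submodules of $M$. The top degree component of such a submodule lies in $\soc M$. Hence $\tau M$ is bounded in degree and is finite-dimensional. The module $M/\tau M$ has zero socle, so $\pd M/\tau M\le1$.

The Hilbert series $h_M(t)=\sum_j\dim M_j\,t^j$ equals $p_M(t)/\Delta(t)$. Here
$$\Delta(t)=1-\sum\nolimits_it^{d_i}+t^\ell=t^\ell\Delta(t^{-1}),$$
and $p_M$ is a Laurent polynomial: each summand $A[-a]$ in the $i$-th term of a finite free resolution of $M$ contributes $(-1)^it^a$. We have $\Delta(1)=2-e<0$. By Descartes' rule of signs, $\Delta$ has exactly two positive roots $\rho<1<\rho^{-1}$, and they are simple.

\begin{lemma}
\label{lemma_growth}
If $M$ is finitely presented and $\dim M=\infty$, then $h_M$ has radius of convergence $\rho$, and $p_M(\rho)\ne0$.
\end{lemma}
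\begin{proof}
The coefficients of $h_M$ are non-negative integers, and infinitely many are nonzero. So the radius of convergence is at most $1$, and by Pringsheim's theorem it is a pole of $p_M/\Delta$. The only possibility is $\rho$.
\end{proof}

\begin{prop}
\label{prop_vanishing}
Let $A$ be of type {\rm (G)} and let $V$ be an arbitrary graded $A$-module. Suppose that $\Ext^i_A(\k,V)=\Ext^i_A(M,V)=0$ for all $i\ge0$, where $M\in\grmod A$ is infinite-dimensional. Then $V=0$.
\end{prop}
\begin{proof}
Assume $V\ne0$. Let $\cW$ consist of all $L\in\grmod A$ with $\Ext^i_A(L,V)=0$ for all $i\ge0$. It contains all finite-dimensional modules. Its objects have no nonzero free summands.

\emph{Step 1: $\cW$ is wide.} For any $L\in\grmod A$ we have $\Ext^2_A(L,V)=0$, because this holds for $\tau L$ and for $L/\tau L$. Let $I$ be the image of a morphism $L\to L'$ in $\cW$. Then $\Hom_A(I,V)$ embeds in $\Hom_A(L,V)=0$. The space $\Ext^1_A(I,V)$ sits between $\Ext^1_A(L',V)=0$ and $\Ext^2_A(L'/I,V)=0$. So $I\in\cW$, and hence the kernel and the cokernel are in $\cW$. Closure under shifts and extensions is clear.

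\emph{Step 2: choice of a minimal module.} Replacing $M$ by $M/\tau M$, we assume $\soc M=0$. By Lemma~\ref{lemma_chain} and \eqref{eq_pd}, there is a submodule $S\subset M$ that is minimal subject to
$$S\ne0,\qquad S\in\cW,\qquad\soc(M/S)=0.$$
It has zero socle, so it is infinite-dimensional. Moreover,
\begin{equation}
\label{eq_min}
\text{every nonzero submodule $S'\subset S$ with $S'\in\cW$ has finite codimension.}
\end{equation}
Indeed, the preimage in $S$ of $\tau(S/S')$ satisfies the same three conditions, so it equals $S$.

\emph{Step 3: the polynomial $p:=p_S$ satisfies $p(\rho)p(\rho^{-1})\ne0$.} Lemma~\ref{lemma_growth} gives $p(\rho)\ne0$. Take a finite free resolution $0\to F_1\to F_0\to S\to0$ and apply $(-)^*=\Hom_A(-,A)$. We get an exact sequence of left modules
$$0\to S^*\to F_0^*\to F_1^*\to C\to0.$$
It is a free resolution of $C$, since $\gldim A=2$. The map $V\otimes_AF_0^*\to V\otimes_AF_1^*$ is bijective, because $S\in\cW$. Therefore $\Tor_2^A(V,C)=V\otimes_AS^*$.

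On the other hand, $\soc V=\Hom_A(\k,V)=0$. By \eqref{eq_soc} we get $\Tor_2^A(V,\tau C)=0$, and so $\Tor_2^A(V,C)=0$. As $S^*$ is free and $V\ne0$, this forces $S^*=0$. Thus $\pd C\le1$ and $p_C(t)=-p(t^{-1})$. We have $C\ne0$ because $S\ne0$, so $C$ is infinite-dimensional by \eqref{eq_pd}. Lemma~\ref{lemma_growth} now gives $p(\rho^{-1})\ne0$.

\emph{Step 4: there is a nonzero morphism $S_{\ge n}\to S[m]$ for some $n$ and some $m\ne0$.} Consider the rational function
$$f(t)=p(t)p(t^{-1})/\Delta(t).$$
Let $f_0$ and $f_\infty$ be its Laurent expansions at $0$ and at $\infty$, and put $f_0-f_\infty=\sum_{m\in\mathbb Z}c_mt^m$. By Step 3, $f$ has a pole at $\rho$. So $f$ is not a Laurent polynomial, and the series $\sum c_mt^m$ is nonzero. This series is annihilated by $\Delta$, so it has infinitely many nonzero coefficients. The identity $f(t^{-1})=t^\ell f(t)$ gives $c_{-m}=-c_{m-\ell}$. Hence $c_m>0$ for some $m\ne0$.

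For $L\in\grmod A$ put $\chi_j(L):=\sum_i(-1)^i\dim\Ext^i_A(L,S)_j$. A free resolution of $L$ shows that $\sum_j\chi_j(L)t^j=p_L(t^{-1})h_S(t)$. For $L=S_{\ge n}$ we have $p_L=p-\Delta\cdot h_{S_{<n}}$, and therefore
$$\sum\nolimits_j\chi_j(S_{\ge n})\,t^j=f_0-t^{-\ell}p(t)\,h_{S_{<n}}(t^{-1}).$$
As $n\to\infty$, the last term stabilizes coefficientwise to $t^{-\ell}p(t)h_S(t^{-1})=f_\infty$. So $\chi_m(S_{\ge n})=c_m>0$ for large $n$. Since $\pd S_{\ge n}\le1$, there is a nonzero morphism $g\colon S_{\ge n}\to S[m]$.

\emph{Step 5: contradiction.} Both $S_{\ge n}$ and $S[m]$ are in $\cW$, hence so are $\im g$ and $\ker g$. By \eqref{eq_min}, $\im g$ has finite codimension in $S[m]$. So $\ker g$ has infinite codimension in $S$, and $\ker g=0$ by \eqref{eq_min}. Thus $\dim S_j=\dim S_{j+m}$ for large $j$, and the coefficients of $h_S$ are bounded. This contradicts Lemma~\ref{lemma_growth}, since $\rho<1$.
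\end{proof}

\section{Subcategories in $\Perf\cA$}

In this section $\cA$ is a dg algebra with cohomology $A$, and we are in one of two situations:
\begin{itemize}
\item $\cA$ is any dg algebra such that $A$ is of type (F);
\item $\cA=\cA(R)$ for a local ring $R$ of type (G).
\end{itemize}
Put $\cD=\Perf\cA$. Since $A$ is coherent, cohomology is a functor $H\colon\cD\to\grmod A$. By the long exact sequence, the preimage of a wide subcategory under $H$ is thick.

We call finite sums of shifts of $\cA$ \emph{free objects}. Any object of $\cD$ with free cohomology is free. Morphisms from a free object are the same as homomorphisms on cohomology.

\subsection{Objects and their cohomology}

The next lemma is a form of the Eilenberg--Moore spectral sequence in a Verdier quotient. We suppress shifts of the internal grading.

\begin{lemma}
\label{lemma_tower}
Let $T\subset\cD$ be thick and let $X,Z\in\cD$. Put $\Phi=\Hom^\bul_{\cD/T}(-,Z)$, and consider the $A$-modules $V=\Phi(\cA)$ and $M=H(X)$.
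\begin{enumerate}
\item There are free objects $G_0,G_2$ and morphisms $G_0\xra{\alpha}X\xra{\beta}G_2[2]$ in $\cD$ such that $\beta\alpha=0$ and $\ker\Phi(\alpha)/\im\Phi(\beta)\cong\Ext^1_A(M,V)$.
\item If $\pd M\le1$, then there is an exact sequence
$$0\to\Ext^1_A(M,V)\to\Phi(X)\to\Hom_A(M,V)\to0,$$
in which the right map is given by composition.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose triangles
$$X_1\xra{u}G_0\xra{\alpha}X\to X_1[1],\qquad G_2\to G_1\xra{\alpha_1}X_1\to G_2[1],$$
with $G_0,G_1$ free and $H(\alpha),H(\alpha_1)$ surjective. As $\gldim A\le2$, the object $G_2$ is free, and $H(G_\bul)$ is a free resolution of $M$. Let $\beta$ be the composition $X\to X_1[1]\to G_2[2]$.

We have $\Phi(G_i)=\Hom_A(H(G_i),V)$. So the second triangle gives an exact sequence
$$0\to\Ext^2_A(M,V)\to\Phi(X_1)\to\Hom_A(H(X_1),V)\to0,$$
whose left term is the image of $\Phi(G_2[1])$. The composition of $\Phi(u)$ with the right map has kernel $\Hom_A(M,V)$ and cokernel $\Ext^1_A(M,V)$. Hence we get an exact sequence
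$$0\to\ker\Phi(u)\to\Hom_A(M,V)\to\Ext^2_A(M,V)\to\coker\Phi(u)\to\Ext^1_A(M,V)\to0.$$
By the first triangle, $\ker\Phi(u)=\im\Phi(\alpha)$ and $\coker\Phi(u)\cong\ker\Phi(\alpha)$. The image of $\Ext^2_A(M,V)$ in $\ker\Phi(\alpha)$ is $\im\Phi(\beta)$. Both statements follow.
\end{proof}

\begin{lemma}
\label{lemma_realize}
Every $M\in\grmod A$ is the cohomology of an object of $\cD$. If $\pd M\le1$, then this object $X_M$ is unique up to isomorphism, and every morphism $M\to H(Z)$ is induced by a morphism $X_M\to Z$.
\end{lemma}
\begin{proof}
Let $\pd M\le1$. Realize a two-term free resolution of $M$ by a morphism of free objects and take the cone. Morphisms lift by Lemma~\ref{lemma_tower}(2) with $T=0$, and uniqueness follows.

In general, write $M=F/M'$ with $F$ free of finite rank. Then $\pd M'\le1$, and the cone of a lift $X_{M'}\to X_F$ of the inclusion has cohomology $M$.
\end{proof}

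\begin{prop}
\label{prop_wide}
Let $T\subset\cD$ be a thick subcategory such that $\pd H(X)\le1$ for all $X\in T$. Then the modules isomorphic to $H(X)$, $X\in T$, form a wide subcategory $\cW$, and $T=H^{-1}(\cW)$.
\end{prop}
\begin{proof}
The last equality follows from the uniqueness in Lemma~\ref{lemma_realize}.

Let $0\to M'\to M\to M''\to0$ be exact with $M',M''\in\cW$. Then $\pd M\le1$, and the cone of a lift $X_{M'}\to X_M$ is $X_{M''}$. So $M\in\cW$.

Let $f\colon M\to M'$ be a morphism in $\cW$ with image $I$. We have $\pd I\le1$, because $I\subset M'$ and $\gldim A\le2$. Lift $M\to I\to M'$ to $X_M\xra{u}X_I\xra{v}X_{M'}$ and put $C=\Cone(vu)\in T$. There is an exact sequence
$$0\to\coker f\to H(C)\to(\ker f)[1]\to0.$$
There is also a morphism $C\to\Cone(v)$ compatible with the morphisms from $X_{M'}$. Since $H(\Cone(v))=\coker f$, it splits the sequence. By Lemma~\ref{lemma_realize}, $C\cong X_{\coker f}\oplus X_{\ker f}[1]$. Hence $\ker f$ and $\coker f$ are in $\cW$.
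\end{proof}

\subsection{The Gorenstein case}

Let $\cA=\cA(R)$ with $R$ of type (G). By \eqref{eq_equiv} we regard $\cP$ as the subcategory of objects in $\cD$ with finite-dimensional cohomology. We show that $\cP$ is the only proper thick subcategory to which Proposition~\ref{prop_wide} does not apply.

\begin{prop}
\label{prop_socle}
Let $T\subset\cD$ be thick. If $\soc H(X)\ne0$ for some $X\in T$, then $T\supset\cP$.
\end{prop}
\begin{proof}
Put $M=H(X)$. By Lemma~\ref{lemma_realize} there is $P\in\cP$ with $H(P)=\tau M\ne0$. We use Lemma~\ref{lemma_tower} with $Z=P$.

Since $\Phi(X)=0$, we have $\Ext^1_A(M,V)=0$. The exact sequence
$$\Ext^1_A(M,V)\to\Ext^1_A(\tau M,V)\to\Ext^2_A(M/\tau M,V)=0$$
gives $\Ext^1_A(\tau M,V)=0$.

Now apply Lemma~\ref{lemma_tower}(1) to the object $P$. Under \eqref{eq_equiv}, free objects correspond to sums of shifts of $\k$. So by Lemma~\ref{lemma_factor} the morphisms $G_0\to P$ and $P\to G_2[2]$ vanish in $\cD/T$. Therefore
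$$\Hom^\bul_{\cD/T}(P,P)=\Phi(P)\cong\Ext^1_A(\tau M,V)=0.$$
This means that $P\in T$. Since $P\ne0$, Corollary~\ref{cor_P} gives $\cP\subset T$.
\end{proof}

\begin{prop}
\label{prop_maximal}
If a thick subcategory $T\subset\cD$ strictly contains $\cP$, then $T=\cD$.
\end{prop}
\begin{proof}
Take $X\in T$ with $\dim H(X)=\infty$. For large $n$ the module $M=H(X)_{\ge n}$ has zero socle. Choose a submodule $M'\subset M$ of codimension one. By \eqref{eq_pd} and Lemma~\ref{lemma_realize}, the inclusions of $M$ and $M'$ into $H(X)$ lift to morphisms $X_M\to X$ and $X_{M'}\to X$. Their cones are in $\cP$, so $X_M,X_{M'}\in T$.

Put $V=\Hom^\bul_{\cD/T}(\cA,\cA)$. By Lemma~\ref{lemma_tower}(2), all functors $\Ext^i_A(-,V)$ vanish on $M$ and on $M'$. Hence they vanish on $\k$. Proposition~\ref{prop_vanishing} gives $V=0$, that is, $\cA\in T$.
\end{proof}

\subsection{The classification}

\begin{theorem}
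\label{theorem_dg}
In both situations, $\cS\mapsto H^{-1}(\Filt\cS)$ is a bijection between semibricks over $A$ and proper thick subcategories in $\Perf\cA$. One has $H^{-1}(\Filt\cS)\subset H^{-1}(\Filt\cS')$ if and only if $\cS\subset\Filt\cS'$.
\end{theorem}
\begin{proof}
The subcategory $H^{-1}(\Filt\cS)$ is thick by Lemma~\ref{lemma_ringel} and proper by Lemma~\ref{lemma_proper}. By Lemma~\ref{lemma_realize}, its image under $H$ is all of $\Filt\cS$. This gives the statement about inclusions. It also gives injectivity, since $\cS$ is recovered from the simple objects of $\Filt\cS$.

Let $T$ be a proper thick subcategory. Suppose first that $\pd H(X)\le1$ for all $X\in T$, which is automatic in type (F). Then $T=H^{-1}(\cW)$ with $\cW$ as in Proposition~\ref{prop_wide}. We have $A\notin\cW$ because $T$ is proper. So $\cW=\Filt\cS$ by Proposition~\ref{prop_length}.

Otherwise we are in type (G), and by \eqref{eq_pd} some $X\in T$ has $\soc H(X)\ne0$. Propositions~\ref{prop_socle} and~\ref{prop_maximal} give $T=\cP=H^{-1}(\Filt\{\k\})$.
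\end{proof}

\begin{theorem}
\label{theorem_main}
Let $R$ be a local ring of type {\rm (F)} or {\rm (G)}. Then
$$\cS\mapsto T_\cS=\{M\in\Dfl(R)\mid\Ext^\bul_R(M,\k)\in\Filt\cS\}$$
is a bijection between semibricks over $A(R)$ and proper thick subcategories in $\Dfl(R)$. One has $T_\cS\subset T_{\cS'}$ if and only if $\cS\subset\Filt\cS'$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop_types}, Theorem~\ref{theorem_dg} applies to $\cA(R)$. Transfer it to $\Dfl(R)$ by \eqref{eq_equiv} and Theorem~\ref{theorem_koszul}.
\end{proof}

\section{Properties of the lattice}

In this section $R$ is of type (F) or (G), and $A=A(R)$.

\begin{corollary}
\label{cor_lattice}
The lattice of thick subcategories in $\Dfl(R)$ has the following properties.
\begin{enumerate}
\item Its minimal nonzero elements are exactly the $T_{\{S\}}$, where $S$ is a brick.
\item Each $T_\cS$ is generated by the minimal subcategories $T_{\{S\}}$, $S\in\cS$. It is finitely generated if and only if $\cS$ is finite.
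\item The subcategory $T_{\{\k\}}$ of perfect complexes is a maximal proper subcategory. In particular, $R$ is dominant if it is Artinian.
\item For a Golod ring the lattice depends only on $\k$ and on the numbers $\dim H^{-j}(K)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Suppose a brick $S'$ is $\{S\}$-filtered. Mapping the last quotient of the filtration onto its first term, we get a nonzero homogeneous endomorphism of $S'$. It is invertible, so $S'$ is a shift of $S$. Thus $T_{\{S\}}$ is minimal. Every nonzero thick subcategory contains one of this form.

(2) The subcategories $T_{\{S\}}$ generate some $T_{\cS'}\subset T_\cS$ with $\cS\subset\Filt\cS'$. Hence $T_{\cS'}=T_\cS$. Each $T_{\{S\}}$ is generated by any of its nonzero objects, so $T_\cS$ is finitely generated if $\cS$ is finite. Conversely, finitely many objects of $T_\cS$ lie in $T_{\cS_0}$ for a finite subset $\cS_0\subset\cS$.

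(3) follows from Lemma~\ref{lemma_proper}, and (4) from fact (c) in Section~\ref{section_rings}.
\end{proof}

For Golod rings, and for Gorenstein algebras with $\m^3=0$, dominance is already known by \cite{KM} and \cite{Ki}.

\begin{example}
Let $I\subset\k[[y_1,y_2]]$ be an ideal of finite colength with $r\ge3$ minimal generators. Then $A$ is free on $r$ generators of degree $2$ and $r-1$ generators of degree $3$. So all ideals $(y_1^a,\,y_1^by_2^c,\,y_2^d)$ with $a>b>0$ and $d>c>0$ give the same lattice as the scheme $X_2$.
\end{example}

The next proposition shows that there are always many bricks. It uses words without overlaps, in the spirit of the good sets of \cite{EL}.

\begin{prop}
\label{prop_wild}
There is a functor $\Theta$ from finite-dimensional representations of the free algebra $\k\{u_1,u_2\}$ to $\grmod A$ such that $\Hom_A(\Theta U,\Theta U')=\Hom(U,U')$, concentrated in degree zero. In particular, $\Theta$ takes bricks to bricks and semibricks to semibricks, injectively.
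\end{prop}
\begin{proof}
In type (F), all words in the generators form a basis of $A$. Let $x,y$ be two generators of degree $2$.

In type (G), take a generator $z=x_i$ of degree $\ell-2\ge3$. After a linear change of the generators of degree $2$, we may assume that $z'=x_i'$ is one of them. Order words of equal degree lexicographically, with $z$ the largest letter. The leading word of the relation is $zz'$, and it does not overlap itself. By the diamond lemma, the words not containing $zz'$ form a basis of $A$. By Proposition~\ref{prop_types} there are two generators $x,y$ of degree $2$ other than $z'$.

In both cases, the product of a basis word and a word in $x,y$, in either order, is a basis word. Put
$$w_0=x^4y^4,\qquad w_1=x^3yxy^3,\qquad w_2=x^3y^2xy^2.$$
Every nonempty proper prefix of these words has more letters $x$ than $y$, and every nonempty proper suffix has fewer. For a representation $(U,u_1,u_2)$ put $u_0=1$ and
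$$g_U=\sum\nolimits_iu_i\otimes w_i\colon U\otimes A[-16]\to U\otimes A,\qquad\Theta U=\coker g_U.$$

A homomorphism $\Theta U\to\Theta U'$ of degree $m$ is induced by a pair $a,b\in\Hom_\k(U,U')\otimes A_m$ with $ag_U=g_{U'}b$. For $m<0$ it is zero. For $m=0$ the equation says that $a=b$ is a homomorphism of representations.

Let $m>0$. Expand $a=\sum a_p\otimes p$ and $b=\sum b_q\otimes q$ in basis words, and compare the coefficients of $pw_0$. We get $a_p=\sum u_i'b_q$, the sum being over all $i,q$ with $w_iq=pw_0$. The word $p$ is nonempty. By the property of prefixes and suffixes, $p=w_ir$ and $q=rw_0$ for some word $r$. Hence $a=g_{U'}\cdot\sum_rb_{rw_0}\otimes r$, and the homomorphism is zero.
\end{proof}

\section{Affine schemes of arbitrary dimension}

Let $R$ be a commutative Noetherian ring. For a prime $\p$ and $M\in D^b(\modd R)$ consider the $A(R_\p)$-module
$$H_\p(M):=\Ext^\bul_{R_\p}(M_\p,\k(\p)).$$
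Let $K(\p)$ be the Koszul complex of the local ring $R_\p$. We use the local-global principle of Benson, Iyengar and Krause \cite[\S5]{BIK}. For a family $\cG\subset D^b(\modd R)$ it says that $M\in\langle\cG\rangle$ if and only if $K(\p)\otimes M_\p\in\langle G_\p\rangle_{G\in\cG}$ in $D^b(\modd R_\p)$ for all $\p$.

\begin{theorem}
\label{theorem_global}
Suppose every $R_\p$ is a complete intersection or is of type {\rm (F)} or {\rm (G)}. Let $M$ be an object and $\cG$ a family of objects in $D^b(\modd R)$. Then $M\in\langle\cG\rangle$ if and only if, for every $\p$, the module $H_\p(M)$ lies in the smallest wide subcategory of $\grmod A(R_\p)$ containing all $H_\p(G)$, $G\in\cG$.
\end{theorem}
\begin{proof}
The condition is necessary, because preimages of wide subcategories are thick.

For the converse, we note that every thick subcategory in $D^b(K(\p))$ is the preimage of a wide subcategory under $\Ext^\bul_{K(\p)}(-,\k(\p))$. In types (F) and (G) this follows from Theorem~\ref{theorem_dg}. For a complete intersection, $K(\p)$ is quasi-isomorphic to an exterior algebra \cite[\S6]{ABIM}, and $A(R_\p)$ is a polynomial algebra. By \cite[\S\S3--4]{CI}, a thick subcategory then consists of all objects whose $\Ext$ module is supported in a given specialization-closed set. The modules with such support form a wide subcategory.

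So the condition implies that $K(\p)\otimes M_\p$ lies in $\langle K(\p)\otimes G_\p\rangle_{G\in\cG}$ in $D^b(K(\p))$. Restricting scalars, we get $K(\p)\otimes M_\p\in\langle G_\p\rangle_{G\in\cG}$. It remains to apply the local-global principle.
\end{proof}

Thus a thick subcategory is determined by a family of wide subcategories, one at each point. In positive dimension we do not determine which families occur.

The next example shows that the hypothesis cannot be dropped.

\begin{example}
\label{example_failure}
Let $R=\k[x,y,z]/(x^2,y^2,z^2,xz,yz)$. This is a Koszul algebra of length $5$. Its Koszul dual is the free product
$$E=B*\k[c],\qquad B=\k\{a,b\}/(ab+ba),$$
with generators of degree $1$. Koszul duality gives an equivalence $D^b(\modd R)^{\op}\cong\Perf E$, under which $\Ext^\bul_R(-,\k)$ becomes cohomology. Let $C\in\Perf E$ be the totalization of the complex
$$E[-3]\xra{\binom{bc}{ac}}E[-1]^2\xra{(a\ b)}E.$$
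Since $E$ is free over $B$, the resolution \eqref{eq_res} for $B$ shows that $H(C)$ is the direct sum of $S=E/(aE+bE)=\k\otimes_BE$ and a shift of $E/cE$. Let $C'$ be $H(C)$ with zero differential. It is also in $\Perf E$.

Let $V$ be the left $B$-module that is the direct sum of countably many copies of each shift of the graded dual of $B$. Then $\Tor_i^B(\k,V)=0$ for $i\ne2$, and $\Tor_2^B(\k,V)\cong\soc V\ne0$. All components of $V$ and of $V/\soc V$ have countably infinite dimension. So we can let $c$ act on $V$ by an isomorphism of degree one onto a graded complement to $\soc V$.

Now $C\otimes_EV$ is acyclic, while $S\otimes_E^LV=\k\otimes^L_BV$ is not. Hence $C'\notin\langle C\rangle$. We have found two complexes over $R$ that have isomorphic modules $\Ext^\bul_R(-,\k)$ and generate different thick subcategories.
\end{example}

\section{An application to localizations of a free algebra}

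Let $A=\k\{x_1,\ldots,x_N\}$, with $N\ge2$ and $\deg x_i=1$. Then $D^b(\coh X_N)\cong\Perf A$, and Theorem~\ref{theorem_dg} applies directly to $\Perf A$. In this description, a good set $\mathcal X\subset A$ in the sense of \cite[\S4]{EL} gives the semibrick $\{A/xA\}_{x\in\mathcal X}$.

By a \emph{matrix} we mean a homomorphism of degree zero between finitely generated free graded modules. For a family $\Sigma$ of matrices let $A[\Sigma^{-1}]$ be the graded universal localization, and put $T(\Sigma):=\langle\Cone(\sigma)\rangle_{\sigma\in\Sigma}$. By \cite[\S6]{EL}, extension of scalars induces a fully faithful functor
\begin{equation}
\label{eq_loc}
(\Perf A)/T(\Sigma)\to\Perf A[\Sigma^{-1}].
\end{equation}
In particular, a matrix $g$ is invertible over $A[\Sigma^{-1}]$ if and only if $\Cone(g)\in T(\Sigma)$. Part (1) below is a graded counterpart of Schofield's theorem \cite{Sc}.

\begin{corollary}
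\label{cor_loc}
Let $\Sigma$ be any family of matrices such that $A[\Sigma^{-1}]\ne0$.
\begin{enumerate}
\item There is a unique semibrick $\cS$ with the following property: a matrix $g$ is invertible over $A[\Sigma^{-1}]$ if and only if $g$ is injective and $\coker g$ is $\cS$-filtered. If $\Sigma$ is finite, so is $\cS$.
\item The homomorphism $A\to A[\Sigma^{-1}]$ is injective.
\end{enumerate}
\end{corollary}
\begin{proof}
The subcategory $T(\Sigma)$ is proper, so it equals $H^{-1}(\Filt\cS)$ for a unique $\cS$. The cohomology of $\Cone(g)$ is $\coker g\oplus(\ker g)[1]$, and $\ker g$ is free. By Lemma~\ref{lemma_proper}, $\cS$-filtered modules have no nonzero free summands. This gives the criterion in (1). It determines $\cS$, because every finitely presented module is the cokernel of an injective matrix. Finiteness follows as in Corollary~\ref{cor_lattice}(2).

Suppose $a\in A_d$ goes to zero in $A[\Sigma^{-1}]$. By \eqref{eq_loc}, the morphism $a\colon A\to A[d]$ factors through some $X\in T(\Sigma)$. The image of $H(X)\to A[d]$ is free, so it splits off $H(X)$ and must be zero. Hence $a=0$.
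\end{proof}

\begin{corollary}
Let $\k$ be finite. There is an algorithm that decides, for a finite family $\Sigma$ and a matrix $g$, whether $g$ is invertible over $A[\Sigma^{-1}]$. Equivalently, membership in finitely generated thick subcategories of $\Perf A$ is decidable.
\end{corollary}
\begin{proof}
If $g$ is invertible over the finitely presented algebra $A[\Sigma^{-1}]$, an exhaustive enumeration will verify this. Otherwise, and only then, there is a finite semibrick $\cS$ such that $H(\Cone(\sigma))\in\Filt\cS$ for all $\sigma\in\Sigma$ and $H(\Cone(g))\notin\Filt\cS$. We run through all finite sets of presentations in parallel with the first enumeration. It remains to test each set.

Minimal presentations, and with them Hilbert series, are computed by linear algebra. A module has a nonzero free summand if and only if it maps onto $A[-j]$, where $j$ is the degree of one of its generators. This can be tested, and such a module is not a brick.

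Let $S$ have no free summands, so that $\Hom_A(S,A)=0$. For any $M\in\grmod A$ the module $M_{\ge b}$ is free, where $b$ is as in Lemma~\ref{lemma_chain}. So $\Hom_A(S,M)$ lies in an explicit finite range of degrees, and it is a computable finite set. Injectivity and surjectivity of a homomorphism are read off from the Hilbert series of its cokernel. Hence we can test whether $\cS$ is a semibrick.

Finally, let $\cS$ be a semibrick and $M\ne0$. If there is no nonzero morphism $S[j]\to M$ with $S\in\cS$, then $M\notin\Filt\cS$. Otherwise choose one. By Lemma~\ref{lemma_ringel}, $M\in\Filt\cS$ if and only if this morphism is injective and its cokernel is in $\Filt\cS$. By Lemma~\ref{lemma_chain}, this recursion passes to a cokernel at most $\dim M_{<b}$ times.
\end{proof}

\end{document}
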